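\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cone}{Cone}
\numberwithin{equation}{section}

\title{Even Artin groups are poly-free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every even Artin group is normally poly-free. In particular, even Artin groups are locally indicable and satisfy the Baum--Connes conjecture with coefficients.
\end{abstract}

\maketitle

A group $G$ is \emph{poly-free} if it has a finite series
\[G=G_0\rhd G_1\rhd\dots\rhd G_k=1\]
whose successive quotients are free, of any rank. It is \emph{normally poly-free} if all the $G_i$ can be chosen normal in $G$. These properties have strong consequences. Poly-free groups are locally indicable, and countable ones satisfy the Baum--Connes conjecture with coefficients. Normally poly-free groups also satisfy the Farrell--Jones conjecture \cite[Theorem~A]{BKW}.

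Let $S$ be a finite set, with a label $m_{st}=m_{ts}\in\{2,4,6,\dots,\infty\}$ for each pair of distinct elements. The associated \emph{even Artin group} is
\[A_S=\langle\, S\mid (st)^{m_{st}/2}=(ts)^{m_{st}/2}\text{ whenever }m_{st}<\infty\,\rangle.\]
Killing the generators outside a subset $T$ gives a retraction $\rho_T\colon A_S\to A_T$. By analogy with braids we call
\[\Br(S)=\bigcap_{v\in S}\ker\rho_{S\setminus\{v\}}\]
the \emph{Brunnian subgroup} of $A_S$.

Bestvina asked whether Artin groups are virtually poly-free \cite[Question~2 and the discussion after it]{Bes}. Br\"uck, Kielak and Wu asked the same for normal poly-freeness \cite{BKW}. This note answers both questions for even Artin groups, without passing to a subgroup of finite index.

\begin{thm}\label{main}
Every even Artin group $A_S$ is normally poly-free. More precisely, its Brunnian subgroup is free, and $A_S$ has a series of normal subgroups whose successive quotients are the groups $\Br(T)$, $\emptyset\neq T\subseteq S$.
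\end{thm}

\begin{cor}\label{cor}
Every even Artin group is locally indicable and left-orderable. It satisfies the strong Atiyah conjecture over $\mathbb C$ and the Baum--Connes conjecture with coefficients.
\end{cor}

Poly-freeness was known for right-angled Artin groups (see \cite{HS}) and for even Artin groups of FC type \cite{BMP}. It was also known when all labels are at least $4$ and when $|S|=3$ \cite{Bla}. Wu reduced the general problem to the case of finite labels \cite{Wu}. None of these results applies, for instance, to the group on four generators with label $4$ on the sides of a square and label $2$ on its diagonals.

We follow the strategy that Gandini and R\"uping used for graph products \cite{GR}. One deletes a vertex $v$, describes the kernel of the retraction through the conjugates of $v$ (as in \cite{HR}), and studies subgroups through their actions on Bass--Serre trees. For a graph product the kernel is a free product. Here it need not be, but for suitable $v$ it is an increasing union of amalgams, each of which attaches a subgroup meeting $\Br(S)$ trivially. The order of attachment comes from a distance function on the Deligne complex, in the spirit of Bestvina--Brady Morse theory \cite{BB}. Injectivity of the edge groups comes from a curvature argument of Gersten--Stallings type \cite{Sta}.

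\section{Preliminaries}

We first fix notation. The \emph{diagram} of $T\subseteq S$ is the graph on $T$ that joins $s$ and $t$ when $m_{st}\geq4$. The \emph{components} of $T$ are those of its diagram. We call $T$ \emph{spherical} if the Coxeter group $W_T$ is finite, and then call the cosets $gA_T$ spherical too.

Let $\Delta(\{x\})$ be the discrete set $\langle x\rangle$. If $4\leq m_{xy}<\infty$, let $\Delta(\{x,y\})$ be the graph whose vertices are the cosets of $\langle x\rangle$ and $\langle y\rangle$ in $A_{\{x,y\}}$. Each element $g$ gives an edge of length $\pi/m_{xy}$ from $g\langle x\rangle$ to $g\langle y\rangle$. For $T=\{x\}$ or $\{x,y\}$, a proper spherical coset $e\subset A_T$ thus determines a point, closed edge or vertex $\sigma(e)$ of $\Delta(T)$. We set $\sigma(A_T)=\emptyset$. The cone on the empty set is a point.

Let $K$ be the realization of the poset of spherical subsets of $S$. For $p\in K$ let $T(p)$ be the least vertex of the open simplex containing $p$, and put $K_T=\{p: T\subseteq T(p)\}$. The \emph{Deligne complex} is
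\[X=(A_S\times K)/\sim,\qquad (g,p)\sim(g',p)\iff g^{-1}g'\in A_{T(p)}.\]
We identify $K$ with $1\times K$. For a spherical coset $e=gA_T$ put $X_e=gK_T$, so that $e\subseteq b$ implies $X_b\subseteq X_e$. As the fundamental chamber of the Davis complex of $W_S$, the complex $K$ has a piecewise Euclidean metric. This induces the \emph{Moussong metric} $d$ on $X$ \cite{CD}.

\begin{prop}\label{facts}
An even Artin group $A_S$ has the following properties.
\begin{enumerate}
\item\label{f:retr} For $T\subseteq S$ the natural map $A_T\to A_S$ is injective. If $T\neq S$, then $\Br(S)$ meets every conjugate of $A_T$ trivially.
\item\label{f:sph} A subset is spherical if and only if its labels are finite and its components have at most two elements.
\item\label{f:girth} Let $4\leq m_{xy}<\infty$. If $x^{a_1}y^{b_1}\cdots x^{a_s}y^{b_s}=1$ with $s\geq1$ and all exponents non-zero, then $s\geq m_{xy}$. Hence $\Delta(\{x,y\})$ has no cycle of length less than $2\pi$.
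\item\label{f:cat} The space $X$ is $\mathrm{CAT}(0)$, and each $X_e$ is compact and convex.
\item\label{f:cone} Let $p\in K$, and let $T_1,\dots,T_k$ be the components of $T=T(p)$. Let $Q$ be the tangent cone of $K_T$ at $p$. The tangent cone of $X$ at $p$ is the metric product
\[\Cone\Delta(T_1)\times\dots\times\Cone\Delta(T_k)\times Q.\]
For a spherical coset $e=e_1\times\dots\times e_k\subseteq A_{T_1}\times\dots\times A_{T_k}$, the tangent cone of $X_e$ at $p$ is $\Cone\sigma(e_1)\times\dots\times\Cone\sigma(e_k)\times Q$.
\item\label{f:disc} For a vertex $o$ of $X$ and $R>0$, the distances $d(o,X_e)$ take only finitely many values in $[0,R]$.
\end{enumerate}
\end{prop}

\begin{proof}
Item \eqref{f:retr} follows from the retractions and the normality of $\Br(S)$. Item \eqref{f:sph} is read off from the classification of finite Coxeter groups. Item \eqref{f:girth} is \cite[Lemma~6]{AS}.

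Charney \cite{Cha} proved that the Moussong metric is $\mathrm{CAT}(0)$ whenever the components of all spherical subsets have at most two elements. The projection $X\to K$ is a retraction that does not increase lengths, so $K$ is convex. The set $K_T$ is the intersection of $K$ with the fixed set of $A_T$. This gives \eqref{f:cat}.

For \eqref{f:cone}, consider the Coxeter cells of the Davis complex that contain $p$. Each is $W_T$-invariant and splits near $p$ as the orthogonal product of $\mathbb R^T$ and the fixed set of $W_T$. So near $p$ the chamber $K$ is the product of the Weyl cone of $W_T$ and $K_T$. For $T'\subseteq T$, the subset $K_{T'}$ corresponds to the face of the Weyl cone fixed by $W_{T'}$. The Weyl cone is a product of rays and of sectors of angle $\pi/m_{xy}$, one for each component of $T$. Gluing copies indexed by $A_T$ gives the stated products.

For \eqref{f:disc}, note that $X$ has finitely many shapes of simplices. So there is $n$ such that every geodesic of length at most $R$ consists of at most $n$ segments, each inside a simplex \cite[Chapter~I.7]{BH}. If $d(o,X_e)\leq R$, then for some simplices $s_1,\dots,s_j$ with $j\leq n$, this distance is the least length of a path that runs through them in order, from $o$ via the faces $s_i\cap s_{i+1}$ to the face $s_j\cap X_e$. That least length depends only on the images of these simplices and faces in the finite complex $K$.
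\end{proof}

To prove Theorem~\ref{main} we have to understand certain subgroups generated by conjugates of a single vertex.

\section{Some special subgroups of the kernel}

Until the proof of Theorem~\ref{main} we assume that all labels are finite. Fix $v\in S$, and put
\[H=A_{S\setminus\{v\}},\qquad N=\ker(A_S\to H),\qquad v_g=gvg^{-1}\quad(g\in H).\]
The kernel of $H*\langle v\rangle\to H$ is free on the $v_g$. Rewriting the $H$-conjugates of the remaining defining relations shows that $N$ is generated by the $v_g$, subject to the relations
\begin{equation}\label{rel}
v_g\,v_{gx}\cdots v_{gx^{n-1}}=v_{gx}\,v_{gx^2}\cdots v_{gx^n}
\qquad(g\in H,\ x\in S\setminus\{v\},\ n=m_{vx}/2).
\end{equation}
Presentations of this kind also underlie \cite{BMP,Bla}.

A \emph{line of type $x$} is a coset $g\langle x\rangle\subseteq H$. Its \emph{relations} are the relations \eqref{rel} for this $x$ and the elements $g$ of the line. A \emph{configuration} $C$ consists of a set of elements of $H$ together with a set of lines contained in that set. Let $N(C)$ be the group with a generator $v_g$ for each element of $C$, subject to the relations of the lines of $C$. There is a natural map $N(C)\to N$.

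For a coset $b=gA_T\subseteq H$, let $[b]$ be the configuration of all elements and lines in $b$. By \eqref{rel} applied to $A_{T\cup\{v\}}$, the group $N([b])$ maps isomorphically onto $g\ker(A_{T\cup\{v\}}\to A_T)g^{-1}\leq N$.

\begin{definition}\label{cross}
A \emph{cap} in $A_{\{x\}}$ is a configuration with at most one element and no lines. For $m_{xy}\geq4$, a \emph{cap} in $A_{\{x,y\}}$ is either empty or determined by a point $\xi\in\Delta(\{x,y\})$. In the second case its lines are the vertices at distance less than $\pi/2$ from $\xi$, and its elements are all elements of these lines.

Let $T\subseteq S\setminus\{v\}$ be spherical with components $T_1,\dots,T_k$, and let $\tau_i$ be a cap in $A_{T_i}$. Write $g\in A_T$ as $(g_1,\dots,g_k)$. The \emph{cross} of these caps is the following configuration.
\begin{itemize}
\item It contains the element $g$ if $g_i$ is an element of $\tau_i$ for some $i$.
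\item It contains the line $g\langle x\rangle$, $x\in T_j$, if $g_j\langle x\rangle$ is a line of $\tau_j$, or if $g_i$ is an element of $\tau_i$ for some $i\neq j$.
\end{itemize}
A cross in $gA_T$ is a left translate by $g$ of a cross in $A_T$.
\end{definition}

\begin{example}
Let $S=\{v,x,y\}$ with $m_{vx}=m_{vy}=4$ and $m_{xy}=2$, so that $H=\mathbb Z^2$. The two coordinate axes form a cross, whose group is free on $v_1,v_x,v_y$. These elements and $v_{xy}$ generate $N$, but $N$ is not free. Otherwise $A_S$ would have Euler characteristic $0$, whereas its presentation complex is aspherical \cite{CD} and has Euler characteristic $1$.
\end{example}

\begin{lemma}\label{cap}
Let $\tau$ be a cap in $A_{\{x,y\}}$ and let $\lambda$ be a vertex of $\Delta(\{x,y\})$. If two distinct neighbours of $\lambda$ each contain an element of $\tau$, then $\lambda$ is a line of $\tau$. In particular, a line containing two elements of $\tau$ is a line of $\tau$.
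\end{lemma}

\begin{proof}
Put $m=m_{xy}\geq4$. Both neighbours are at distance less than $\pi/2+\pi/m$ from $\xi$. Suppose that $\lambda$ is at distance at least $\pi/2$ from $\xi$. Then the geodesics from $\xi$ to the two neighbours avoid $\lambda$. Together with the two edges at $\lambda$ they contain a cycle of length less than $\pi+4\pi/m\leq2\pi$. This contradicts Proposition~\ref{facts}\eqref{f:girth}. For the last statement, use the lines of the other type through the two elements.
\end{proof}

Let $T$ be as in Definition~\ref{cross} and put $U=\{x\in T: m_{vx}=2\}$. We call the members of
\[A_T/A_U=\prod_{i=1}^k A_{T_i}/A_{T_i\cap U}\]
\emph{points}. A \emph{row} of type $x\in T\setminus U$ is the image in $A_T/A_U$ of a line of type $x$. The exponent sum of $x$ numbers the points of such a row by $\mathbb Z$. If $x\in T_j$, only the $j$-th coordinate varies along the row.

The points and rows \emph{of} a configuration $C\subseteq[A_T]$ are the images of its elements and of its lines with types outside $U$. Let $\Theta_C$ be their incidence graph, and put $\Theta=\Theta_{[A_T]}$.

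\begin{lemma}\label{geom}
Let $C$ be a cross in $A_T$.
\begin{enumerate}
\item\label{g:conn} Two elements of $C$ that define the same point are joined by a chain of lines of $C$ with types in $U$.
\item\label{g:sub} A row containing two points of $C$ is a row of $C$.
\item\label{g:girth} Every cycle in $\Theta$ has at least $8$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{g:conn} Let $g,g'$ be the two elements, with $g_i\in\tau_i$ and $g'_j\in\tau_j$. Keeping $g_i$ fixed, we can move the other coordinates of $g$ to those of $g'$ along lines of $C$ with types in $U$. If $i\neq j$, we then move the $i$-th coordinate in the same way, keeping $g'_j$ fixed.

If $i=j$, it remains to join $g_i$ to $g_i'$ inside $\tau_i$. These elements are equal if $|T_i|=1$ or $T_i\cap U=\emptyset$. Let $T_i=\{x,y\}$. If $T_i\subseteq U$, we use that the lines of a cap span a connected subgraph of $\Delta(T_i)$. If $T_i\cap U=\{y\}$ and $g_i\neq g_i'$, both lie on one line of type $y$, which belongs to $\tau_i$ by Lemma~\ref{cap}.

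\eqref{g:sub} Let the row have type $x\in T_j$, and let $p,p'$ be the two points. Suppose that for some $i\neq j$ their common $i$-th coordinate is represented by an element of $\tau_i$. Then the row is the image of a line of $C$ with that element as its $i$-th coordinate.

Otherwise the distinct coordinates $p_j$ and $p'_j$ are both represented by elements of $\tau_j$, so $T_j=\{x,y\}$. The $j$-th coordinate of the row is the image of a line $\lambda\subset A_{T_j}$ of type $x$. If $y\notin U$, then $\lambda$ contains two elements of $\tau_j$. If $y\in U$, then $p_j$ and $p'_j$ are neighbours of $\lambda$ that contain elements of $\tau_j$. In both cases $\lambda$ is a line of $\tau_j$ by Lemma~\ref{cap}.

\eqref{g:girth} Along a cycle each row changes exactly one coordinate, and a coordinate that changes must change at least twice. So a cycle with at most three rows lies in a copy of the incidence graph of a single factor. That graph is a vertex, a star, $\Delta(T_i)$, or the barycentric subdivision of $\Delta(T_i)$. Now apply Proposition~\ref{facts}\eqref{f:girth}.
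\end{proof}

\begin{lemma}\label{frei}
If $C$ is a cross in a spherical coset of $H$, then $N(C)\to N$ is injective.
\end{lemma}

\begin{proof}
After a translation the coset is $A_T$. It suffices to show that $N(C)\to N([A_T])$ is injective. Let $D$ be either $C$ or $[A_T]$.

For $x\in U$ the relation \eqref{rel} reads $v_g=v_{gx}$. By Lemma~\ref{geom}\eqref{g:conn}, which is obvious for $[A_T]$, the group $N(D)$ has one generator $v_p$ for each point $p$ of $D$. Its remaining relations are those of the rows of $D$. Let $V_r$ be the group presented by the points and relations of a row $r$. It is the group of a single line, so it embeds in $N$ and hence in $N(D)$. The group $N(D)$ is the direct limit of the groups $V_p=\langle v_p\rangle\cong\mathbb Z$ and $V_r$ under the inclusions $V_p\leq V_r$ for $p\in r$.

Let $Z_D$ be the simplicial complex with vertex set
\[N(D)\ \sqcup\ \coprod_pN(D)/V_p\ \sqcup\ \coprod_rN(D)/V_r.\]
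Its simplices are the edges $\{f,fV_p\}$, the triangles $\{f,fV_p,fV_r\}$ with $p\in r$, and their faces. The group $N(D)$ acts with the cone on $\Theta_D$ as a strict fundamental domain, and it is the direct limit of the stabilizers of that domain. So $Z_D$ is simply connected \cite[II.12.20]{BH}. Give each edge $\{f,fV_p\}$ length $1$, and make each triangle Euclidean with angles $\pi/4,\pi/2,\pi/4$ at $f,fV_p,fV_r$. There are three kinds of links.
\begin{itemize}
\item The link of $f$ is $\Theta_D$, with edges of length $\pi/4$. Its cycles have at least $8$ edges by Lemma~\ref{geom}\eqref{g:girth}.
\item The link of $fV_p$ is the complete bipartite graph on $V_p$ and the rows of $D$ through $p$, with edges of length $\pi/2$.
\item The link of $fV_r$ is the bipartite graph joining $h\in V_r$ to $hV_p$ for each $p\in r$, with edges of length $\pi/4$.
\end{itemize}
Consider a cycle with $2s$ edges in the third link. It gives a relation $v_{p_1}^{a_1}\cdots v_{p_s}^{a_s}=1$ in which all $a_i\neq0$ and cyclically consecutive points are distinct. Let $r$ have type $x$, and let $k_i$ be the exponent sum of $x$ in $p_i$. The relation is conjugate to
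\[v^{a_1}x^{k_2-k_1}v^{a_2}x^{k_3-k_2}\cdots v^{a_s}x^{k_1-k_s}=1,\]
so $s\geq m_{vx}\geq4$ by Proposition~\ref{facts}\eqref{f:girth}. Thus no link has a cycle shorter than $2\pi$, and $Z_D$ is $\mathrm{CAT}(0)$ \cite[II.5.4 and II.5.6]{BH}.

The natural map $Z_C\to Z_{[A_T]}$ identifies each link with a subgraph of the corresponding link. We claim that every reduced edge path of length less than $\pi$ between vertices of this subgraph lies in it. At $fV_r$ the two links are equal. At $fV_p$ such a path has at most one edge, and the subgraph is full. At $f$ it has at most three edges. There $\Theta_C$ contains every edge at each of its rows, so we only need to consider paths $p,r,p'$ between two points of $C$. These lie in $\Theta_C$ by Lemma~\ref{geom}\eqref{g:sub}.

The claim shows that $Z_C\to Z_{[A_T]}$ is a local isometry. A local isometry between complete $\mathrm{CAT}(0)$ spaces is an isometric embedding \cite[II.4.14]{BH}. On the vertices of the first kind our map is the homomorphism $N(C)\to N([A_T])$, which is therefore injective.
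\end{proof}

The next lemma assembles $H$ from spherical cosets attached along crosses.

\begin{lemma}\label{order}
There is a well-ordered family $(b_\alpha)$ of spherical cosets of $H$ with the following properties. Every line of $H$ lies in some $b_\alpha$. For each $\alpha$, the intersection of $[b_\alpha]$ with $C_\alpha=\bigcup_{\gamma<\alpha}[b_\gamma]$ is a cross in $b_\alpha$.
\end{lemma}

\begin{proof}
Let $X$ be the Deligne complex of $H$ and fix a vertex $o$. For a spherical coset $e$ put $h(e)=d(o,X_e)$. Let $p_e$ be the unique point of $X_e$ closest to $o$; it exists by Proposition~\ref{facts}\eqref{f:cat}. Write $p_e=(g,q)$ with $q\in K$, and put $\hat e=gA_{T(q)}$. This coset depends only on the point $p_e$. It contains $e$, and $p_{\hat e}=p_e$.

Call $b$ \emph{critical} if $\hat b=b$. Every $\hat e$ is critical, so every line lies in a critical coset. By Proposition~\ref{facts}\eqref{f:disc} we can well-order the critical cosets so that $h$ is non-decreasing. This is our family.

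Let $b$ be critical and let $e\subseteq b$ be an element or a line. Then
\begin{equation}\label{earlier}
e\text{ lies in an earlier critical coset}\iff h(e)<h(b).
\end{equation}
Indeed, if $h(e)<h(b)$, then $\hat e$ is earlier than $b$. Conversely, let $e$ lie in an earlier critical coset $b'$, so that $h(e)\leq h(b')\leq h(b)$. If $h(e)=h(b)$, then $p_b$ and $p_{b'}$ are both closest points of $X_e$. They would coincide, forcing $b=b'$.

After translating everything, including $o$, we may assume that $b=A_T$. Then $p=p_b$ lies in $K$ and $T(p)=T$. If $p=o$, the intersection in question is empty, which is a cross. Otherwise let
\[\xi=(\xi_1,\dots,\xi_k,\xi_0),\qquad \xi_i\in\Cone\Delta(T_i)\ \ (i\geq1),\quad \xi_0\in Q,\]
be the unit vector at $p$ pointing to $o$, in the coordinates of Proposition~\ref{facts}\eqref{f:cone}. Write $\langle\xi,\eta\rangle=|\xi||\eta|\cos\angle(\xi,\eta)$. This pairing is additive over the factors of a product.

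The function $d(o,\cdot)$ is convex, and its derivative at $p$ in the direction $\eta$ is $-\langle\xi,\eta\rangle$ \cite[II.3.6]{BH}. Hence $h(e)<h(b)$ if and only if $\langle\xi,\eta\rangle>0$ for some $\eta$ tangent to $X_e$ at $p$. Taking $e=b$ gives $\langle\xi_0,\eta_0\rangle\leq0$ for all $\eta_0\in Q$. So for $e=e_1\times\dots\times e_k$ we have $h(e)<h(b)$ exactly when some $i\geq1$ satisfies the following condition:
\[\xi_i\neq0,\text{ and }\sigma(e_i)\text{ contains a direction at angle less than }\pi/2\text{ from }\xi_i.\]
If $|T_i|=1$, at most one element $e_i$ satisfies it, and the line $A_{T_i}$ does not. If $|T_i|=2$, an edge of $\Delta(T_i)$ satisfies it if and only if one of its endpoints does, because edges have length at most $\pi/4$. In both cases the elements and lines satisfying the condition form a cap $\tau_i$. By \eqref{earlier}, the intersection in question is the cross of these caps.
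\end{proof}

\begin{lemma}\label{nonsph}
If $S\setminus\{v\}$ is not spherical, then $\Br(S)$ is free.
\end{lemma}

\begin{proof}
Use the notation of Lemma~\ref{order}. Put $N_\alpha=N(C_\alpha)$ and $E_\alpha=N(C_\alpha\cap[b_\alpha])$. Comparing presentations shows that $N_{\alpha+1}$ is the pushout of
\[N_\alpha\longleftarrow E_\alpha\longrightarrow N([b_\alpha]).\]
By Lemma~\ref{frei} the map $E_\alpha\to N$ is injective. It factors through each of these two arrows, so both are injective, and
\[N_{\alpha+1}=N_\alpha*_{E_\alpha}N([b_\alpha])\]
is an amalgamated product. At a limit ordinal $N_\alpha$ is the direct limit of the earlier groups. The $b_\alpha$ contain all lines, so the last group of this system is $N$. Thus the $N_\alpha$ form a continuous increasing chain of subgroups from $1$ to $N$.

Put $B_\alpha=\Br(S)\cap N_\alpha$. The group $N([b_\alpha])$ lies in a conjugate of $A_{T\cup\{v\}}$ with $T$ spherical, and $T\cup\{v\}\neq S$ by hypothesis. By Proposition~\ref{facts}\eqref{f:retr}, $\Br(S)$ meets every conjugate of $N([b_\alpha])$ trivially. So $B_{\alpha+1}$ acts on the Bass--Serre tree of the amalgam with trivial edge stabilizers. Since $\Br(S)$ is normal, the vertex stabilizers are trivial or conjugate to $B_\alpha$.

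It follows that $B_{\alpha+1}$ is the free product of $B_\alpha$, some conjugates of $B_\alpha$, and a free group \cite[Section~I.5.4]{Ser}. In particular, if $B_\alpha$ is free, any basis of it extends to a basis of $B_{\alpha+1}$. Taking unions at limit ordinals, we obtain by transfinite induction a basis of $\Br(S)\cap N=\Br(S)$.
\end{proof}

Groups on three generators need a separate argument. Their poly-freeness is due to Blasco-Garc\'ia \cite{Bla}. We include a short proof of the statement we need.

\begin{lemma}\label{three}
Let $S=\{v,x,y\}$ with $m_{xy}\geq4$, and suppose that $m_{vx}$ and $m_{vy}$ are not both $2$. Then $N$ is free.
\end{lemma}

\begin{proof}
Put $m=m_{xy}$ and $\mu=2\cos(\pi/m)\geq\sqrt2$. Consider
\[x\mapsto\begin{pmatrix}1&\mu\\0&1\end{pmatrix},\qquad y\mapsto\begin{pmatrix}1&0\\-\mu&1\end{pmatrix}.\]
The image of $xy$ has trace $-2\cos(2\pi/m)$, so its $(m/2)$-th power is $\pm I$. We therefore obtain a homomorphism $H\to\mathrm{SL}_2(\mathbb R)$. Its image lies in a Hecke group, which is discrete \cite{Hec}. Let $p,q$ be the columns of the image of $g$, and put $f(g)=|p|^2+|q|^2$. By discreteness we can well-order $H$ so that $f$ is non-decreasing. We have
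\begin{align*}
f(gx^k)&=f(g)+2k\mu\langle p,q\rangle+k^2\mu^2|p|^2,\\
f(gy^k)&=f(g)-2k\mu\langle p,q\rangle+k^2\mu^2|q|^2.
\end{align*}
Say that $v_g$ \emph{leads} a relation \eqref{rel} if $g$ is the largest element occurring in it. Since $f$ is strictly convex along lines, the leading generator sits at one of the two ends of the relation. It occurs only once, so the relation expresses it as a word in smaller generators.

Suppose that $v_g$ leads a relation of type $x$ with other end $gx^{\varepsilon n}$, where $n=m_{vx}/2$ and $\varepsilon=\pm1$. Then $f(gx^{\varepsilon n})\leq f(g)$, which gives
\[-\varepsilon\langle p,q\rangle\geq n\mu|p|^2/2.\]
So $g$ determines $\varepsilon$, and hence the relation. Likewise $v_g$ leads at most one relation of type $y$, and if it does, then $|\langle p,q\rangle|\geq n'\mu|q|^2/2$ with $n'=m_{vy}/2$. Both cannot happen. Since $nn'\geq2$, they would give $\langle p,q\rangle^2\geq|p|^2|q|^2$, although $p$ and $q$ are linearly independent.

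Thus each generator leads at most one relation. Eliminating the leading generators by recursion along the well-order shows that the others form a basis of $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first show that $\Br(S)$ is free, now allowing infinite labels. If $m_{st}=\infty$, then
\[A_S=A_{S\setminus\{s\}}*_{A_{S\setminus\{s,t\}}}A_{S\setminus\{t\}},\]
and $\Br(S)$ acts freely on the Bass--Serre tree by Proposition~\ref{facts}\eqref{f:retr}. So assume that all labels are finite.

The case $|S|\leq1$ is clear. If $S=\{v,x\}$, then \eqref{rel} shows that $N$ is free on $v_1,v_x,\dots,v_{x^{n-1}}$, and $\Br(S)\leq N$. If $S$ is spherical and $|S|\geq3$, then $A_S=A_T\times A_{S\setminus T}$ for some non-empty proper subset $T$, and $\Br(S)$ is trivial. If $S$ is not spherical, it contains three elements with connected diagram by Proposition~\ref{facts}\eqref{f:sph}. For $|S|=3$ we apply Lemma~\ref{three}. For $|S|\geq4$ we choose $v$ outside these three elements and apply Lemma~\ref{nonsph}.

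Now list the non-empty subsets of $S$ as $T_1,\dots,T_l=S$ in order of non-decreasing size. Put
\[G_0=A_S,\qquad G_j=\bigcap_{i\leq j}\ker\rho_{T_i}.\]
These subgroups are normal, $G_l=1$, and $G_{j-1}/G_j\cong\rho_{T_j}(G_{j-1})$. Every non-empty proper subset of $T_j$ occurs earlier in the list, so $\rho_{T_j}(G_{j-1})\leq\Br(T_j)$. For $i<j$ the set $T_i\cap T_j$ is a proper subset of $T_j$, so $\Br(T_j)\leq G_{j-1}$. Hence $G_{j-1}/G_j\cong\Br(T_j)$, which is free.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Free groups are locally indicable, and local indicability passes to extensions. Locally indicable groups are left-orderable \cite{BuH} and satisfy the strong Atiyah conjecture over $\mathbb C$ \cite{JL}. The Baum--Connes conjecture with coefficients holds for countable free groups, and it passes to extensions with torsion-free quotient \cite{Oy}. It therefore holds for countable poly-free groups, as observed in \cite[Remark~2]{BKW}.
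\end{proof}

\begin{rem}
Evenness cannot be dropped from Theorem~\ref{main}. The braid group on five strands has a non-trivial finitely generated perfect commutator subgroup \cite{GL}, so it is not poly-free. Our argument depends on the retractions $\rho_T$, and it does not address Bestvina's question when some label is odd. The groups $\Br(T)$ typically have infinite rank, so the theorem also does not decide whether all even Artin groups are residually finite.
\end{rem}

\end{document}
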